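\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Right-angled Artin groups and products of free groups\\ in Cremona groups}
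\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no Cremona group contains all right-angled Artin groups. More
precisely, the group of birational transformations of a complex variety of
dimension $n$ contains at most $n$ mutually commuting non-amenable subgroups,
and at most $n-1$ if they all commute with an element of infinite order. Both
bounds are sharp, and they determine exactly which direct products of free
groups embed in each Cremona group. As consequences we obtain linear lower
bounds for the dimension of faithful birational actions of braid groups and
mapping class groups. The general form of the theorem also shows that
Thompson's group $F$ embeds in no Cremona group.
\end{abstract}

\section{Introduction and statement of results}

The right-angled Artin group $A_\Delta$ of a finite simple graph $\Delta$ has
one generator for each vertex, subject only to the condition that adjacent
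generators commute. Direct products of finitely generated free groups are the
simplest examples. These groups are torsion free and linear \cite{HW}, and they
act faithfully in very low dimension: every one of them embeds in the group of
area preserving diffeomorphisms of the $2$-sphere \cite{Ka,KK}.

We study the corresponding question for birational transformations. Write
$\Bir(X)$ for the group of birational transformations of an irreducible complex
variety $X$, and $\Cr_n=\Bir(\PP^n_\C)$ for the Cremona group of rank $n$. Being
linear, each right-angled Artin group embeds in some $\Cr_n$. Can $n$ be chosen
independently of the group? In particular, can $\Cr_n$ contain arbitrarily long
direct products of non-abelian free groups?

Finitely generated subgroups of $\Cr_2$ are well understood through an action
on an infinite dimensional hyperbolic space \cite{Ca1}, but few restrictions are
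known in higher rank; see the survey \cite{Ca2}. There are restrictions on
finite subgroups \cite{PS}. Cornulier \cite{Co} showed that finitely generated
subgroups are sofic and have solvable word problem. Cantat and Xie \cite{CX}
obtained strong restrictions on subgroups with property (T), such as
$\SL_m(\Z)$ for $m\geq 3$. None of these results excludes a right-angled Artin
group, and to our knowledge no such group was known not to embed in $\Cr_3$.

We answer both questions in the negative, with the best possible bound:
\emph{if $\Bir(X)$ contains $k$ mutually commuting non-amenable subgroups then
$k\leq\dim X$, and the inequality is strict if some element of infinite order
commutes with all of them} (Corollary \ref{nonamenable}).

In Section \ref{padic} we prove a bound of this kind for analytic maps of a
$p$-adic polydisc which are close to the identity. The method of that section is
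known. The use of $p$-adic points to study groups of automorphisms goes back to
Bass and Lubotzky \cite{BL}, and the passage from maps to flows to Bell \cite{Be}
and Poonen \cite{Po}. Cantat and Xie \cite{CX}, and then Abboud \cite{Ab},
derived dimension bounds from the resulting Lie algebras of vector fields. For
groups of regular automorphisms our bound follows readily from their method,
since a finite index subgroup then preserves a polydisc. For birational actions
the points of indeterminacy get in the way. Cantat and Xie overcome this using
property (T), or a weak form of it, and no such property is available for free
groups.

Our contribution, in Sections \ref{frames} and \ref{commuting}, is to do
without a subgroup of finite index. As in Cornulier's proof of soficity, the
group acts approximately on the points of $X$ over a field with $q$ elements. We
add first order data to these points, and twist them by a central element using
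Hrushovski's estimate, which Amerik \cite{Am} used to find an invariant polydisc
for an iterate of a single map. The resulting set has size polynomial in $q$. A
word of length $q^{1/4}$ is defined at most of its points, and a non-amenable
group has far too many elements of this length for their images to be distinct.
The coincidences produce non-commuting elements which preserve a polydisc, and
one polydisc serves for all of the commuting subgroups at once.

In Section \ref{raag} we return to right-angled Artin groups, and find the least
rank of a Cremona group containing a given direct product of free groups. We
also treat braid groups, mapping class groups and automorphism groups of free
groups. In Section \ref{wreath} we apply the main theorem to wreath products and
to Thompson's group $F$. We do not determine the least rank for an arbitrary
right-angled Artin group.

\section{Background on $p$-adic analytic maps}\label{padic}

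Let $p$ be an odd prime and let $\cO$ be the ring of Witt vectors of $\Fb$. This
is a complete discrete valuation ring of characteristic zero, with maximal ideal
$p\cO$ and residue field $\Fb$. We normalise the absolute value by $|p|=1/p$.
Let $z=(z_1,\ldots,z_n)$, and let $\cO\langle z\rangle$ be the ring of power
series over $\cO$ whose coefficients tend to $0$. The \emph{Tate algebra}
$T=\cO\langle z\rangle[1/p]$ is an integral domain. With the norm given by the
largest absolute value of a coefficient, it is a Banach algebra over $\cO[1/p]$
in which the polynomials are dense. Its continuous derivations over $\cO[1/p]$
are therefore the \emph{vector fields} $\sum a_i\,\partial/\partial z_i$ with
$a_i\in T$. We set
\[
\cD_n=\{\,g\in\cO\langle z\rangle^n : g(z)\equiv z \pmod p\,\}.
\]
This set is closed under composition. The next lemma is a form of the theorem of
Bell and Poonen \cite{Be,Po}; see also \cite{CX}.

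\begin{lemma}\label{log}
To each $g\in\cD_n$ one can associate a vector field $\partial_g$ in such a way
that $\partial_g=0$ if and only if $g$ is the identity, and
$[\partial_g,\partial_h]=0$ if and only if $g$ and $h$ commute.
\end{lemma}

\begin{proof}
Let $\phi$ be the endomorphism $u\mapsto u\circ g$ of $T$. Since
$u\circ g\equiv u\pmod p$ for $u\in\cO\langle z\rangle$, the operator $\phi-1$
has norm at most $1/p$. As $p$ is odd, $1/p<p^{-1/(p-1)}$. Hence the series
$\partial_g=\log\phi$ converges to an operator of norm at most $1/p$, and
$\phi^N=\exp(N\partial_g)$ for all $N\geq1$. As $N$ runs through the powers of
$p$ we have $\phi^N\to1$ and $(\phi^N-1)/N\to\partial_g$. Dividing the identity
\[
(\phi^N-1)(uv)=(\phi^N-1)(u)\cdot\phi^N(v)+u\cdot(\phi^N-1)(v)
\]
by $N$ and passing to the limit shows that $\partial_g$ is a derivation. Both
assertions now follow, because $\phi$ determines $g$ and each of $\phi$ and
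$\partial_g$ is a limit of polynomials in the other.
\end{proof}

The following rank argument is of a classical kind; compare \cite{ET,Ab}.

\begin{prop}\label{local}
Let $g_1,h_1,\ldots,g_k,h_k\in\cD_n$. Suppose that $g_i$ does not commute with
$h_i$, and that $g_i$ and $h_i$ commute with $g_j$ and $h_j$ whenever $i\neq j$.
Then $k\leq n$. If some element $g_0\in\cD_n$ other than the identity commutes
with all of the $g_i$ and $h_i$, then $k\leq n-1$.
\end{prop}

\begin{proof}
Vector fields extend to derivations of the fraction field $L$ of $T$, and they
span a vector space of dimension $n$ over $L$.

Suppose that $Z_1,\ldots,Z_r$ are commuting vector fields, linearly independent
over $L$, where $r\geq0$. Let $U=\sum a_jZ_j$ and $V=\sum b_jZ_j$, with
$a_j,b_j\in L$, and suppose that both commute with every $Z_l$. From
$0=[Z_l,U]=\sum_jZ_l(a_j)Z_j$ we get $Z_l(a_j)=0$ for all $l$ and $j$. In the
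same way $Z_l(b_j)=0$, and so $[U,V]=0$. Consequently, if two vector fields
commute with every $Z_l$ but not with each other, at least one of them lies
outside the span of the $Z_l$.

We start with the empty list, or with the list $(\partial_{g_0})$ if $g_0$ is
given. For $i=1,\ldots,k$ in turn, Lemma \ref{log} and the preceding paragraph
allow us to append one of $\partial_{g_i}$ and $\partial_{h_i}$ so that the list
remains commuting and linearly independent. The final list has $k$, respectively
$k+1$, members.
\end{proof}

\section{Birational transformations and frames}\label{frames}

Throughout this section $X$ is an irreducible complex variety of dimension
$n\geq1$, $G$ is a finitely generated subgroup of $\Bir(X)$, and $f$ is an
element of the centre of $G$. The case $f=1$ is allowed, and is all that is
needed for the bound $k\leq n$. We fix a finite symmetric generating set $S$ of
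$G$ containing $f$, and write $|g|$ for word length.

We first choose a model over $\Z_p$. Replacing $X$ by a dense open subset, we
may assume that it is smooth and affine and has an \'etale map to $\mathbb A^n$.
Each $s\in S$ restricts to an open immersion of a dense open subset of $X$ into
$X$. These data are defined over a finitely generated subring $R$ of $\C$.
After enlarging $R$, all of the properties just listed hold over $R$, the fibres
are geometrically irreducible of dimension $n$, and each of the open subsets
meets every fibre \cite[\S\S8, 9, 17]{EGA}. By a theorem of Cassels \cite{Cas},
a finitely generated integral domain of characteristic zero embeds in $\Z_p$ for
infinitely many primes $p$. We fix one such embedding of $R$, with $p$ odd. By
base change we obtain
\begin{itemize}
\item a smooth affine scheme $\cX$ over $\Z_p$, whose generic fibre and special
fibre $Y$ are geometrically irreducible of dimension $n$;
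\item an \'etale map $\pi\colon\cX\to\mathbb A^n_{\Z_p}$;
\item a faithful action of $G$ on $\cX$ by birational transformations over
$\Z_p$, in which each $s\in S$ restricts to an open immersion $\cU_s\to\cX$ on
an open subscheme $\cU_s$ that meets $Y$.
\end{itemize}
The action is faithful because the map $R\to\Z_p$ is injective. The scheme $\cX$
is integral and separated, so two morphisms representing the same birational
transformation agree wherever both are defined.

We say that $g\in G$ is \emph{regular at} $y\in Y(\Fb)$ if it restricts to an
open immersion into $\cX$ on a Zariski neighbourhood of $y$ in $\cX$. Using
$\pi$ to identify the tangent spaces of $Y$ with $\Fb^{\,n}$, we then regard the
differential $d_yg$ as an element of $\GL_n(\Fb)$.

\begin{defn}
A \emph{frame} over $y\in Y(\Fb)$ is a pair $\omega=(\xi,M)$, where
$\xi\in\cX(\cO/p^2\cO)$ reduces to $y$ and $M\in\GL_n(\Fb)$. If $g$ is regular
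at $y$ we set
\[
g\omega=(g(\xi),\,d_yg\cdot M),
\]
and otherwise $g\omega$ is undefined. We write $G_\omega$ for the set of
$g\in G$ such that $g\omega$ is defined and equal to $\omega$.
\end{defn}

If $g\omega$ is defined then $g^{-1}(g\omega)$ is defined and equals $\omega$.
If $h(g\omega)$ is defined then $(hg)\omega$ is defined and equals it. Thus each
$g$ is injective on the frames where it is defined, $G_\omega$ is a subgroup,
and
\begin{equation}\label{coset}
g\omega=h\omega\quad\Longrightarrow\quad g^{-1}h\in G_\omega .
\end{equation}

\begin{lemma}\label{stab}
For every frame $\omega$ there is an injective map $G_\omega\to\cD_n$ which
takes products to compositions.
\end{lemma}

\begin{proof}
Let $\omega=(\xi,M)$ lie over $y$. By smoothness $\xi$ lifts to a point
$x\in\cX(\cO)$. The completed local ring of $\cX_\cO$ at $y$ is
$\cO[[t_1,\ldots,t_n]]$, where $t=\pi-\pi(x)$. An element $g\in G_\omega$
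induces a continuous automorphism of this ring over $\cO$, given by an $n$-tuple
of power series
\[
\hat g(t)=a+Bt+(\text{terms of degree at least }2)\in\cO[[t]]^n .
\]
Here $a=\pi(g(x))-\pi(x)$ is divisible by $p^2$, since $g(\xi)=\xi$, and
$B\equiv I\pmod p$, since $d_yg=I$. Put $\tilde g(z)=p^{-1}\hat g(pz)$. This
multiplies the terms of degree $d$ by $p^{d-1}$, so $\tilde g\in\cD_n$. The map
$g\mapsto\tilde g$ respects composition. It is injective because the local ring
of $\cX$ at $y$ embeds in $\cO[[t]]$ and has the function field of $\cX$ as its
field of fractions.
\end{proof}

For a power $q$ of $p$, let $\sigma=\sigma_q$ be the automorphism of $\cO$
lifting the map $c\mapsto c^q$ of $\Fb$. It fixes $\Z_p$. It therefore acts on
$Y(\Fb)$ and on frames, preserves the set of points of each $\cU_s$, and
commutes with the partially defined action of $G$.

We use the following special case of a theorem of Hrushovski \cite{Hr}, of which
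a geometric proof is given by Shuddhodan and Varshavsky \cite{SV}. When
$\varphi$ is the inclusion it is the estimate of Lang and Weil \cite{LW}.

\begin{thm}[Hrushovski]\label{HLW}
Let $Y$ be a geometrically irreducible variety of dimension $n$ over $\F_p$, let
$V\subset Y$ be a dense open subset, and let $\varphi\colon V\to Y$ be an open
immersion. As $q$ tends to infinity through the powers of $p$,
\[
\#\{\,y\in V(\Fb):\varphi(y)=\sigma_q(y)\,\}=q^n+O(q^{n-1/2}).
\]
\end{thm}

\begin{prop}\label{finite}
There is a constant $C$ such that, for every sufficiently large power $q$ of
$p$, there is a non-empty finite set $\Omega_q$ of frames with the following
properties.
\begin{itemize}
\item[\rm(i)] $\#\Omega_q\leq 2q^{n^2+2n}$.
\item[\rm(ii)] For each $\omega\in\Omega_q$, some positive power of $f$ lies in
$G_\omega$.
\item[\rm(iii)] For each $g\in G$, the proportion of $\omega\in\Omega_q$ such
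that $g\omega$ is undefined or lies outside $\Omega_q$ is at most
$C|g|q^{-1/2}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $P_q$ be the set of points $y\in Y(\Fb)$ which lie in $\cU_f$ and satisfy
$f(y)=\sigma(y)$. Let $\Omega_q$ be the set of frames $\omega$ over points of
$P_q$ which satisfy $f\omega=\sigma\omega$. By Theorem \ref{HLW},
$\#P_q=q^n+O(q^{n-1/2})$.

(i) We show that exactly $q^n\cdot\#\GL_n(\F_q)$ elements of $\Omega_q$ lie over
each $y\in P_q$. Write $B=d_yf$. The condition on $M$ is $\sigma(M)=BM$. By
Lang's theorem \cite{La}, the map $M\mapsto\sigma(M)M^{-1}$ of $\GL_n(\Fb)$ to
itself is onto, so there is a solution $M_0$. The set of all solutions is then
$M_0\GL_n(\F_q)$.

Now fix a lift $\xi_0\in\cX(\cO/p^2\cO)$ of $y$. Since $\pi$ is \'etale, the
lifts $\xi$ of $y$ correspond bijectively to the vectors $v\in\Fb^{\,n}$, by
$\pi(\xi)=\pi(\xi_0)+pv$. The points $f(\xi)$ and $\sigma(\xi)$ have the same
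reduction, so they are equal exactly when their images under $\pi$ are equal.
This condition reads $\sigma(v)-Bv=c$, for a vector $c$ independent of $v$. With
$v=M_0u$ it becomes $\sigma(u)-u=\sigma(M_0)^{-1}c$, which has exactly $q^n$
solutions. This gives the stated count. It follows that, for large $q$, the set
$\Omega_q$ is non-empty and satisfies (i).

(ii) The finite set $\Omega_q$ is permuted by $\sigma$, and $f$ agrees with
$\sigma$ on it. Hence $f^j\omega$ is defined and equal to $\sigma^j\omega$ for
all $j\geq1$, and this is $\omega$ for some $j$.

(iii) For $s\in S$, let $V_s$ be the set of points $y$ of $Y\cap\cU_f\cap\cU_s$
such that $s(y)\in\cU_f$. It is a dense open subset of $Y$, because $Y$ is
irreducible and $s$ restricts to an open immersion $Y\cap\cU_s\to Y$. Theorem
\ref{HLW}, applied to the restriction of $f$ to $V_s$, shows that only
$O(q^{n-1/2})$ points of $P_q$ lie outside $V_s$. The fibres of
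$\Omega_q\to P_q$ all have the same size. So there is a constant $C$ such that,
for each $s\in S$ and all large $q$, the proportion of frames in $\Omega_q$ not
lying over $V_s$ is at most $Cq^{-1/2}$.

Let $\omega\in\Omega_q$ lie over a point $y$ of $V_s$. Then $f(y)=\sigma(y)$
lies in $\cU_s$ and $s(y)$ lies in $\cU_f$, so both $s(f\omega)$ and
$f(s\omega)$ are defined. Since $fs=sf$ in $G$,
\[
f(s\omega)=s(f\omega)=s(\sigma\omega)=\sigma(s\omega).
\]
Thus $s\omega\in\Omega_q$.

Finally, write $g=s_\ell\cdots s_1$ with $s_j\in S$ and $\ell=|g|$. Starting from
$\omega_0=\omega\in\Omega_q$, put $\omega_j=s_j\omega_{j-1}$ for as long as
$\omega_{j-1}$ lies over $V_{s_j}$. All of these frames belong to $\Omega_q$. The
map $\omega\mapsto\omega_{j-1}$ is injective where defined, so the proportion of
$\omega$ for which the process first fails at step $j$ is at most $Cq^{-1/2}$. If
it never fails then $g\omega=\omega_\ell\in\Omega_q$. Summing over $j$ proves
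(iii).
\end{proof}

\section{Commuting subgroups of birational transformation groups}\label{commuting}

\begin{defn}
Let $H$ be a subgroup of a finitely generated group $G$. We say that $H$ is
\emph{far from abelian in $G$} if the following holds. For every $D>0$ and all
sufficiently large $\ell$, there is a probability measure on the finite set
$\{h\in H:|h|\leq\ell\}$ which gives mass less than $\ell^{-D}$ to every left
coset of every abelian subgroup of $H$.
\end{defn}

Length is measured in $G$, and $H$ need not be finitely generated. The condition
does not depend on the choice of finite generating set of $G$.

\begin{thm}\label{main}
Let $X$ be an irreducible complex variety of dimension $n\geq1$, and let $G$ be
a finitely generated subgroup of $\Bir(X)$. Let $H_1,\ldots,H_k$ be mutually
commuting subgroups of $G$, each far from abelian in $G$. Then $k\leq n$. If the
centre of $G$ contains an element of infinite order, then $k\leq n-1$.
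\end{thm}

\begin{proof}
Let $f$ be a central element of infinite order if there is one, and let $f=1$
otherwise. We use the notation of Section \ref{frames}. Let $q$ be a large power
of $p$ and put $\ell=\lfloor q^{1/4}\rfloor$. Apply the definition with
$D=4(n^2+2n)+1$. For $q$ large enough we obtain, for each $i$, a probability
measure $\mu_i$ on the elements of $H_i$ of length at most $\ell$ such that
\begin{equation}\label{small}
\mu_i(hA)<\frac{1}{4q^{n^2+2n}}\leq\frac{1}{2\,\#\Omega_q}
\end{equation}
for every $h\in H_i$ and every abelian subgroup $A$ of $H_i$.

For $\omega\in\Omega_q$, let $E_i(\omega)$ be the set of $h\in H_i$ such that
$h\omega$ is defined and belongs to $\Omega_q$. By Proposition
\ref{finite}(iii), the average over $\omega\in\Omega_q$ of
$1-\mu_i(E_i(\omega))$ is at most $C\ell q^{-1/2}\leq Cq^{-1/4}$. The proportion
of $\omega$ for which $\mu_i(E_i(\omega))<1/2$ is therefore at most $2Cq^{-1/4}$.
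Taking $q$ so large that $2kCq^{-1/4}<1$, we find a single frame
$\omega\in\Omega_q$ with
\[
\mu_i(E_i(\omega))\geq 1/2\qquad\text{for all }i=1,\ldots,k .
\]

For each $i$, some fibre of the map $E_i(\omega)\to\Omega_q$,
$h\mapsto h\omega$, has mass at least $1/(2\,\#\Omega_q)$. By \eqref{coset} this
fibre lies in one left coset of $H_i\cap G_\omega$. It follows from
\eqref{small} that $H_i\cap G_\omega$ is not abelian.

Thus $G_\omega$ contains $k$ mutually commuting non-abelian subgroups, and Lemma
\ref{stab} and Proposition \ref{local} give $k\leq n$. If $f$ has infinite order
then, by Proposition \ref{finite}(ii), $G_\omega$ also contains a non-trivial
central element, and the same results give $k\leq n-1$.
\end{proof}

Amenability will always refer to groups with the discrete topology.

\begin{lemma}\label{kesten}
Every non-amenable subgroup $H$ of a finitely generated group $G$ is far from
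abelian in $G$.
\end{lemma}

\begin{proof}
The group $H$ contains a finitely generated non-amenable subgroup $K$. Let $\nu$
be the uniform measure on a finite symmetric generating set of $K$. By Kesten's
theorem \cite{Ke}, convolution by $\nu$ has norm $\rho<1$ on $\ell^2(K)$.

Let $A$ be an abelian subgroup of $K$. Since $A$ is amenable, the representation
of $K$ on $\ell^2(K/A)$ is weakly contained in the regular representation
\cite[Appendices F and G]{BHV}. So $\nu$ acts on $\ell^2(K/A)$ with norm at most
$\rho$, and for all $h\in K$ and $m\geq1$ we have
\[
\nu^{*m}(hA)=\langle\nu^{*m}*\delta_A,\delta_{hA}\rangle\leq\rho^m .
\]
A coset of an abelian subgroup of $H$ meets $K$ either in the empty set or in a
coset of an abelian subgroup of $K$, so it satisfies the same bound. The measure
$\nu^{*m}$ is supported on elements of length at most $cm$ in $G$, for a constant
$c$. It remains to take $m=\lfloor\ell/c\rfloor$.
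\end{proof}

\begin{cor}\label{nonamenable}
Let $X$ be an irreducible complex variety of dimension $n\geq1$, and let
$H_1,\ldots,H_k$ be mutually commuting non-amenable subgroups of $\Bir(X)$. Then
$k\leq n$. If an element $f\in\Bir(X)$ of infinite order commutes with every
$H_i$, then $k\leq n-1$.
\end{cor}

\begin{proof}
Replace each $H_i$ by a finitely generated non-amenable subgroup. Let $G$ be
generated by these subgroups, together with $f$ in the second case, and apply
Lemma \ref{kesten} and Theorem \ref{main}.
\end{proof}

\section{Right-angled Artin groups and braid groups}\label{raag}

We write $F_r$ for the free group of rank $r$.

\begin{thm}\label{products}
Let $A=\Z^j\times F_{r_1}\times\cdots\times F_{r_k}$, where $j,k\geq0$ and each
$r_i\geq2$, and let $n\geq1$.
\begin{itemize}
\item[\rm(i)] If $j=0$, then $A$ embeds in $\Cr_n$ if and only if $n\geq k$.
\item[\rm(ii)] If $j\geq1$, then $A$ embeds in $\Cr_n$ if and only if $n\geq k+1$.
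\end{itemize}
The conditions on $n$ remain necessary if $A$ is replaced by a subgroup of finite
index, and $\Cr_n$ by $\Bir(X)$ for any irreducible complex variety $X$ of
dimension $n$. In particular, no group $\Bir(X)$ contains all right-angled Artin
groups.
\end{thm}

\begin{proof}
A subgroup of finite index in $A$ meets each $F_{r_i}$ in a non-abelian free
group, and meets $\Z^j$ non-trivially if $j\geq1$. So necessity follows from
Corollary \ref{nonamenable}. Conversely, $\Z^j$ and each $F_{r_i}$ embed in
$\PGL_2(\C)$, and $\PGL_2(\C)^n$ acts faithfully on the rational variety
$(\PP^1)^n$.
\end{proof}

This also shows that both bounds in Corollary \ref{nonamenable} are attained in
every dimension. For a general graph $\Delta$ it gives the following obstruction.
Suppose that $\Delta$ has a full subgraph obtained from the complete graph on
$2k$ vertices by deleting $k$ disjoint edges. The corresponding generators span a
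copy of $(F_2)^k$, so $A_\Delta$ has no faithful birational action in dimension
less than $k$.

Let $B_m$ denote the braid group on $m$ strings, and $\Mod_g$ the mapping class
group of the closed orientable surface of genus $g$.

\begin{cor}\label{braid}
Suppose that a subgroup of finite index in $\Gamma$ embeds in $\Bir(X)$, where
$X$ is an irreducible complex variety.
\begin{itemize}
\item[\rm(i)] If $\Gamma=B_m$ with $m\geq3$, then $\dim X\geq\lfloor(m+1)/2\rfloor$.
\item[\rm(ii)] If $\Gamma=\Mod_g$ with $g\geq2$, then $\dim X\geq\lfloor3g/2\rfloor$.
\item[\rm(iii)] If $\Gamma=\Aut(F_m)$ with $m\geq2$, then $\dim X\geq2m-3$.
\end{itemize}
\end{cor}

\begin{proof}
The hypotheses of Corollary \ref{nonamenable} pass to subgroups of finite index,
so it is enough to exhibit suitable subgroups of $\Gamma$. Dehn twists about two
curves with geometric intersection number $2$ generate a free group of rank two
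\cite[Chapter 3]{FM}. Every essential four-holed sphere or one-holed torus
contains such a pair of curves.

(i) In the disc with $m$ punctures, take nested circles $c_0,\ldots,c_k$, where
$k=\lfloor(m-1)/2\rfloor$ and $c_i$ encloses $2i+1$ punctures. The regions
between consecutive circles are four-holed spheres. They support $k$ mutually
commuting non-abelian free groups, all of which commute with the full twist.

(ii) Take $g$ disjoint one-holed tori. Their complement is a $g$-holed sphere,
which contains $\lfloor(g-2)/2\rfloor$ disjoint essential four-holed spheres. We
obtain $\lfloor3g/2\rfloor-1$ mutually commuting non-abelian free groups, all of
which commute with the twist about the boundary of one of the tori.

(iii) Let $x_1,\ldots,x_m$ be a basis and let $K=\langle x_1,x_2\rangle$. For
each $i\geq3$, consider the automorphisms $x_i\mapsto ux_i$ with $u\in K$, and
the automorphisms $x_i\mapsto x_iu$ with $u\in K$, fixing the other basis
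elements. These form $2m-4$ mutually commuting free groups of rank two. As they
fix $K$ pointwise, they also commute with the group of inner automorphisms by
elements of $K$.
\end{proof}

These bounds have the correct order of growth. The group $\Aut(F_m)$, and hence
its subgroup $B_m$, acts faithfully on the variety $\SL_2(\C)^m$ of dimension
$3m$. A subgroup of finite index in $\Mod_g$ acts faithfully on a character
variety of dimension $6g-6$. For actions by regular automorphisms, Cantat and Xie
\cite{CX} proved the lower bound $2g-1$, which is stronger than (ii) when
$g\geq3$. The point of (ii) is that it holds for all birational actions.

\section{Wreath products and Thompson's group}\label{wreath}

Theorem \ref{main} also applies to some amenable groups. Recall that the wreath
product $N\wr\Z$ is the semidirect product of $\bigoplus_{j\in\Z}N$ by an
infinite cyclic group $\langle t\rangle$ which shifts the coordinates.

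\begin{prop}\label{lamp}
If $N$ is a non-abelian group, then $N\wr\Z$ does not embed in $\Bir(X)$ for any
irreducible complex variety $X$.
\end{prop}

\begin{proof}
We may assume that $N$ is generated by two non-commuting elements $a$ and $b$, so
that $G=N\wr\Z$ is generated by $a$, $b$ and $t$. Fix $k\geq1$. For
$0\leq i<k$, let $H_i$ be the direct sum of the copies $t^jNt^{-j}$ with
$j\equiv i\pmod k$. These $k$ subgroups commute. Since $k$ is arbitrary, by
Theorem \ref{main} it suffices to show that each of them is far from abelian in
$G$.

Choose $c_0,\ldots,c_{m-1}$ independently and uniformly from $\{1,a,b\}$, and let
$\mu$ be the distribution of
\[
\prod_{r=0}^{m-1}t^{i+rk}\,c_r\,t^{-i-rk}\in H_i .
\]
This element has length at most $(2k+1)m$. In each coordinate, a coset of an
abelian subgroup of $H_i$ projects to a coset of an abelian subgroup of $N$, and
such a coset cannot contain all of $1$, $a$ and $b$. Its mass under $\mu$ is
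therefore at most $(2/3)^m$. Taking $m=\lfloor\ell/(2k+1)\rfloor$ completes the
proof.
\end{proof}

Thompson's group $F$ is the group of orientation preserving piecewise linear
homeomorphisms of $[0,1]$ with finitely many breakpoints, all dyadic, and with
slopes that are powers of $2$. Every proper quotient of $F$ is abelian
\cite{CFP}.

\begin{cor}
For every irreducible complex variety $X$, every homomorphism from Thompson's
group $F$ to $\Bir(X)$ has abelian image.
\end{cor}

\begin{proof}
The elements of $F$ supported in $[1/4,1/2]$ form a subgroup isomorphic to $F$.
Choose $t\in F$ with $t(1/4)=1/2$. The images of $(1/4,1/2)$ under the powers of
$t$ are disjoint, so this subgroup and $t$ generate a copy of $F\wr\Z$. By
Proposition \ref{lamp}, no homomorphism $F\to\Bir(X)$ is injective.
\end{proof}

The groups $H_i$ in Theorem \ref{main} cannot merely be assumed non-abelian,
since every finite group acts faithfully on some curve. We do not know whether it
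is enough for them to be finitely generated and not virtually abelian. For
instance, $\Z\wr\Z$ is not far from abelian in itself, so our argument does not
apply to its direct powers. We also leave open the problem of computing, from the
graph $\Delta$, the least $n$ such that $A_\Delta$ embeds in $\Cr_n$.

\begin{thebibliography}{99}

\bibitem{Ab}
{\bf M Abboud,}
{\it Actions of nilpotent groups on complex algebraic varieties},
Int. Math. Res. Not. (2023)

\bibitem{Am}
{\bf E Amerik,}
{\it Existence of non-preperiodic algebraic points for a rational self-map of
infinite order},
Math. Res. Lett. 18 (2011) 251--256

\bibitem{BL}
{\bf H Bass, A Lubotzky,}
{\it Automorphisms of groups and of schemes of finite type},
Israel J. Math. 44 (1983) 1--22

\bibitem{BHV}
{\bf B Bekka, P de la Harpe, A Valette,}
{\it Kazhdan's Property (T)},
Cambridge University Press (2008)

\bibitem{Be}
{\bf J\,P Bell,}
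{\it A generalised Skolem--Mahler--Lech theorem for affine varieties},
J. London Math. Soc. 73 (2006) 367--379

\bibitem{CFP}
{\bf J\,W Cannon, W\,J Floyd, W\,R Parry,}
{\it Introductory notes on Richard Thompson's groups},
Enseign. Math. 42 (1996) 215--256

\bibitem{Ca1}
{\bf S Cantat,}
{\it Sur les groupes de transformations birationnelles des surfaces},
Ann. of Math. 174 (2011) 299--340

\bibitem{Ca2}
{\bf S Cantat,}
{\it The Cremona group},
Algebraic Geometry: Salt Lake City 2015,
Proc. Sympos. Pure Math. 97.1 (2018) 101--142

\bibitem{CX}
{\bf S Cantat, J Xie,}
{\it Algebraic actions of discrete groups: the $p$-adic method},
Acta Math. 220 (2018) 239--295

\bibitem{Cas}
{\bf J\,W\,S Cassels,}
{\it An embedding theorem for fields},
Bull. Austral. Math. Soc. 14 (1976) 193--198

\bibitem{Co}
{\bf Y Cornulier,}
{\it Sofic profile and computability of Cremona groups},
Michigan Math. J. 62 (2013) 823--841

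\bibitem{ET}
{\bf D\,B\,A Epstein, W\,P Thurston,}
{\it Transformation groups and natural bundles},
Proc. London Math. Soc. 38 (1979) 219--236

\bibitem{FM}
{\bf B Farb, D Margalit,}
{\it A Primer on Mapping Class Groups},
Princeton University Press (2012)

\bibitem{EGA}
{\bf A Grothendieck,}
{\it \'El\'ements de g\'eom\'etrie alg\'ebrique IV}, parts 3 and 4,
Publ. Math. IH\'ES 28 (1966) and 32 (1967)

\bibitem{Hr}
{\bf E Hrushovski,}
{\it The elementary theory of the Frobenius automorphisms},
arXiv:math/0406514

\bibitem{HW}
{\bf T Hsu, D\,T Wise,}
{\it On linear and residual properties of graph products},
Michigan Math. J. 46 (1999) 251--259

\bibitem{Ka}
{\bf M Kapovich,}
{\it RAAGs in Ham},
Geom. Funct. Anal. 22 (2012) 733--755

\bibitem{Ke}
{\bf H Kesten,}
{\it Full Banach mean values on countable groups},
Math. Scand. 7 (1959) 146--156

\bibitem{KK}
{\bf S-h Kim, T Koberda,}
{\it Anti-trees and right-angled Artin subgroups of braid groups},
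Geom. Topol. 19 (2015) 3289--3306

\bibitem{La}
{\bf S Lang,}
{\it Algebraic groups over finite fields},
Amer. J. Math. 78 (1956) 555--563

\bibitem{LW}
{\bf S Lang, A Weil,}
{\it Number of points of varieties in finite fields},
Amer. J. Math. 76 (1954) 819--827

\bibitem{Po}
{\bf B Poonen,}
{\it $p$-adic interpolation of iterates},
Bull. London Math. Soc. 46 (2014) 525--527

\bibitem{PS}
{\bf Y Prokhorov, C Shramov,}
{\it Jordan property for Cremona groups},
Amer. J. Math. 138 (2016) 403--418

\bibitem{SV}
{\bf K\,V Shuddhodan, Y Varshavsky,}
{\it The Hrushovski--Lang--Weil estimates},
Algebr. Geom. 9 (2022) 651--687

\end{thebibliography}

\end{document}
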